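\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bft}{\mathbf{t}}
\newcommand{\bfHC}{\mathbf{HC}}
\newcommand{\bfHP}{\mathbf{HP}}
\newcommand{\Cyc}{\mathcal{C}yc}
\newcommand{\VCyc}{\mathcal{VC}yc}
\newcommand{\sma}{\wedge}
\DeclareMathOperator{\Or}{Or}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Rt}{Rt}
\DeclareMathOperator{\holim}{holim}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{addendum}[theorem]{Addendum}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

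\title{Homotopy limits, assembly, and Burghelea's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The homotopy limit that defines periodic cyclic homology need not commute
with assembly. For a group with a finite classifying space, the assertion that
it does is Burghelea's conjecture of 1985. We prove the conjecture for every
element which, for at least one prime $p$, lies in no subgroup isomorphic to
$\bbZ[1/p]$. In particular it holds for all residually finite groups with a
finite dimensional classifying space. The method also shows that a
torsion-free quotient of a group of cohomological dimension $d$ by an infinite
cyclic normal subgroup has cohomological dimension $d-1$. This gives the case
of period two of a conjecture of Talelli, and a dimension bound for
classifying spaces for the family of virtually cyclic subgroups.
\end{abstract}

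\maketitle

\section{Introduction}

Let $G$ be a torsion-free group and let $EG(\Cyc)$ be the classifying space
for its family of cyclic subgroups. Periodic cyclic homology is the homotopy
limit of cyclic homology along Connes' operator $S$. So there is a natural map
\[
\bft\colon EG(\Cyc)_+\sma_{\Or(G)}\holim_i\Sigma^{-2i}\bfHC
\to
\holim_i EG(\Cyc)_+\sma_{\Or(G)}\Sigma^{-2i}\bfHC ,
\]
where $\bfHC$ is the $\Or(G)$-spectrum whose value at $G/H$ is the cyclic
homology spectrum of $\bbQ H$. There are groups for which $\bft$ fails to be a
weak equivalence. The simplest case of our main result is that it is one under
the following two assumptions:
\begin{enumerate}
\item $G$ has a finite dimensional model for $BG$.
\item $G$ is residually finite.
\end{enumerate}
Below we replace (2) by a much weaker condition on roots of elements, we allow
some torsion, and we prove an integral version.

Maps of this kind were studied by L\"uck, Reich and Varisco \cite{LRV}. Their
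Theorem~1.2 commutes a homotopy limit with a smash product over the orbit
category, provided that the spectra are uniformly bounded below and the
$G$-space has finite isotropy groups and satisfies homological finiteness
conditions. This is what one needs to prove \emph{injectivity} of assembly
maps by trace methods \cite{LRRV17,LRRV19}. For topological cyclic homology
with finite coefficients, Clausen, Mathew and Morrow later showed that no
finiteness is required \cite{CMM}. These results do not apply to $\bft$: the
spectra $\Sigma^{-2i}\bfHC$ are rational and have no common lower bound, and
$EG(\Cyc)$ has infinite isotropy groups. In fact $\bft$ is the assembly map
for periodic cyclic homology, and the difficulty is its \emph{surjectivity}.

To formulate the problem in terms of groups we need some notation. For
$g\in G$ let $Z_g$ be its centralizer and put
\[
W_g=Z_g/\langle g\rangle .
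\]
We write $\cd$ and $\cd_\bbQ$ for the cohomological dimension over $\bbZ$ and
over $\bbQ$. If $BG$ is finite dimensional, then $\bft$ is a weak equivalence
if and only if the following question has a positive answer for all $g\neq1$
(Lemma~\ref{lem:reformulation}).

\begin{question}\label{question}
Let $G$ be a group with a finite dimensional model for $BG$ and let $g\ne1$.
Is $H_n(W_g;\bbQ)=0$ for all sufficiently large $n$?
\end{question}

Burghelea \cite{Bu} conjectured that the answer is yes if $BG$ is finite.
Eckmann \cite{Eck} gave a positive answer for solvable groups, for linear
groups in characteristic zero and in dimension at most two. Ji \cite{Ji}
treated hyperbolic groups, and Emmanouil \cite{Em} proved inheritance
properties. Engel and Marcinkowski \cite{EM} added further classes of
geometric origin, such as mapping class groups and $3$-manifold groups, and
gave a counterexample of type $F_\infty$ and infinite dimension. The best
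known consequence of Burghelea's conjecture is the Bass trace conjecture. A
recent preprint \cite{OAI} proves the latter for all groups, but it concerns
only traces of projective modules.

Let $p$ be a prime. A \emph{$p$-tower} over $g$ is an infinite sequence
$g=g_0,g_1,g_2,\ldots$ in $G$ with $g_{i+1}^p=g_i$. An element of infinite
order has a $p$-tower if and only if it lies in a subgroup isomorphic to
$\bbZ[1/p]$. We call an element \emph{exceptional} if it has infinite order
and has a $p$-tower for \emph{every} prime $p$.

\begin{theorem}\label{the:main}
Let the following be given:
\begin{itemize}
\item A group $G$ and an element $g\in G$ of infinite order.
\item A contractible $G$-$CW$-complex $X$.
\item A prime $p$.
\end{itemize}
Assume that:
\begin{enumerate}
\item[(A)] $X$ has finite isotropy groups and finite dimension $d$.
\item[(B)] $G$ has no element of order $p$.
\item[(C)] There is no $p$-tower over $g$.
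\end{enumerate}
Then $\cd_\bbQ W_g=\cd_\bbQ Z_g-1\le d-1$. In particular $H_n(W_g;\bbQ)=0$
for all $n\ge d$.
\end{theorem}

The proof is completed in Section~\ref{sec:proof}. Nothing is assumed to be
finitely generated, and $g$ may have roots of all orders. The proof also
describes the $p$-torsion in high degrees. Let
$\Rt(g)=\{h\in G\mid h^p=g\}$; the group $Z_g$ acts on this set by
conjugation.

\begin{addendum}\label{add}
In the situation of Theorem~\ref{the:main} the inclusions $Z_h\subset Z_g$
induce for $n>pd$ an isomorphism
\[
\bigoplus_{(h)\in Z_g\backslash\Rt(g)}H_n(Z_h/\langle g\rangle;\bbZ_{(p)})
\xrightarrow{\ \cong\ }H_n(W_g;\bbZ_{(p)}).
\]
\end{addendum}

For cyclic homology we obtain the following.

\begin{corollary}\label{cor:HP}
Let $G_0\subset G$ be a subgroup of finite index which has a finite
dimensional model for $BG_0$ and contains no exceptional element of $G_0$.
Then for all $n\in\bbZ$
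\[
HP_n(\bbQ G)\cong\bigoplus_{(g),\ |g|<\infty}\ \bigoplus_{j\in\bbZ}
H_{n+2j}(Z_g;\bbQ),
\]
where $(g)$ runs through the conjugacy classes of elements of finite order. If
$G=G_0$, then both $\bft$ and the assembly map
$BG_+\sma\bfHP(\bbQ)\to\bfHP(\bbQ G)$ are weak equivalences.
\end{corollary}

\begin{example}\label{exa:classes}
A residually finite group has no exceptional elements. Indeed, let the image
of $g$ in a finite quotient have order divisible by $p$. Then this image is
not a $p^k$-th power for large $k$, so there is no $p$-tower over $g$.

There are also no exceptional elements if the translation numbers of the
elements of infinite order are bounded away from zero, or simply if
$\bbZ[1/p]$ fails to embed for a single prime $p$. Burghelea's conjecture
therefore holds for all these groups.
\end{example}

When $W_g$ is torsion-free, a simpler form of the argument works over $\bbZ$.

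\begin{theorem}\label{the:integral}
Let $G$ be a group with $\cd G<\infty$ and let $C\subset G$ be an infinite
cyclic normal subgroup such that $G/C$ is torsion-free. Then
$\cd G/C=\cd G-1$.
\end{theorem}

The equality is classical once $\cd G/C$ is known to be finite; the content of
the theorem is the finiteness. Talelli conjectured that a torsion-free group
whose cohomology is periodic after some steps has finite cohomological
dimension \cite{Ta}. We obtain the case where the periodicity is given by a
class of degree two.

\begin{corollary}\label{cor:Talelli}
Let $W$ be a torsion-free group and $x\in H^2(W;\bbZ)$. Suppose that for some
$k$ the map $x\cup-\colon H^n(W;M)\to H^{n+2}(W;M)$ is bijective for all
$n\ge k$ and all $\bbZ W$-modules $M$. Then $\cd W<\infty$.
\end{corollary}

The groups $G/C$ also control the size of the classifying space $EG(\VCyc)$
for the family of virtually cyclic subgroups, which appears in the source of
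the Farrell--Jones assembly map. The following bound was known under
additional hypotheses on normalizers \cite{LW}. It is proved in
Section~\ref{sec:families}.

\begin{corollary}\label{cor:VCyc}
Let $G$ have a $d$-dimensional model for $BG$. Suppose that each non-trivial
element lies in exactly one maximal cyclic subgroup. Then there is a model for
$EG(\VCyc)$ of dimension at most $d+1$.
\end{corollary}

\begin{remark}[The method and its sources]
The groups $H_n(W_g;\bbQ)$ vanish in high degrees as soon as the Euler class
$e$ of the extension $Z_g\to W_g$ is rationally nilpotent. We adjoin a central
$p$-th root of $g$, which replaces $e$ by $pe$. The enlarged group acts on
$X^p$, as in Serre's theorem on subgroups of finite index \cite{Se}. Comparing
the two Gysin sequences shows that, away from the roots of $g$, the homology
of $W_g$ is $p$-divisible in high degrees. An integral cohomology class
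vanishes on a divisible group, and this forces nilpotence.

The contribution of the roots (Lemma~\ref{lem:vanishing}) is a homological
form of Brown's localization theorem in Farrell cohomology
\cite[Section~X.7]{Br}. The same phenomenon underlies Kaledin's
non-commutative Cartier isomorphism \cite{Ka}. Infinitely divisible elements
are also the exceptional case in Linnell's work on the Bass conjecture
\cite{Li}. As far as we know, the comparison of $e$ with $pe$ and the
induction over roots are new.
\end{remark}

\begin{remark}[What remains open]
We do not prove Burghelea's conjecture for exceptional elements. Such elements
can occur in groups with a finite classifying space, by Sapir's embedding
theorem \cite{Sa}. Our proof does use (C): it shows that
$H_n(W_g;\bbZ_{(p)})$ has no divisible subgroup for large $n$, and this is
false for $G=\bbZ[1/p]$. We do not know whether (C) is needed for the
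conclusion of Theorem~\ref{the:main}.
\end{remark}

The last example of this introduction illustrates the roles of (A) and (C).

\begin{example}
Let $G$ be the Heisenberg group with generators $g,a_i,b_i$ for $i\ge1$, where
$[a_i,b_i]=g$ and all other pairs of generators commute. Conditions (B) and
(C) hold for all $p$. The group $W_g$ is free abelian, and $S$ acts on
$H_*(W_g;\bbQ)=\Lambda^*(W_g\otimes\bbQ)$ by contraction with a symplectic
form of infinite rank. This contraction is surjective, by the hard Lefschetz
theorem for large finite dimensional symplectic subspaces. So the class of $g$
contributes to $HP_*(\bbQ G)$, and $\bft$ is not a weak equivalence. Thus
finite dimensionality is essential.

Now let $G$ be the amalgamated product of infinite cyclic groups
$\langle h_n\rangle$, $n\ge2$, along the common subgroup generated by
$g=h_n^n$. It has a $2$-dimensional classifying space, and $W_g$ is the free
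product of the groups $\bbZ/n$. Here $g$ has roots of every order and $W_g$ is
not virtually torsion-free. Nevertheless (C) holds for every $p$, since a
non-trivial finite subgroup of $W_g$ lies in a unique conjugate of a factor.
\end{example}

\section{Basics about central extensions}\label{sec:basics}

Let $Z$ be a group, let $g\in Z$ be central of infinite order, and put
$W=Z/\langle g\rangle$. Denote by $e\in H^2(W;\bbZ)$ the class of this
extension. For $m\ge1$ let $\langle\tau\rangle$ be an infinite cyclic group
and define
\[
Z^{(m)}=\bigl(Z\times\langle\tau\rangle\bigr)/\langle g^{-1}\tau^m\rangle .
\]
It contains $Z$ as a normal subgroup with quotient $\bbZ/m$, and $Z^{(1)}=Z$.
It is a central extension of $W$ by $\langle\tau\rangle$, obtained from $Z$ by
pushing out along $g\mapsto\tau^m$. Its class is therefore $me$. In other
words, $BZ^{(m)}$ is the total space of the oriented circle bundle over $BW$
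with Euler class $me$.

Let $B'\to BW$ be a map, regarded as an inclusion by means of the mapping
cylinder, and let $E'\to B'$ be the pullback of this bundle. For coefficients
in a commutative ring there is the exact Gysin sequence
\begin{multline}\label{eq:gysin}
H_{n+2}(BZ^{(m)},E')\to H_{n+2}(BW,B')\xrightarrow{me\cap-}H_n(BW,B')\\
\to H_{n+1}(BZ^{(m)},E').
\end{multline}
The space $B'$ may be empty.

\begin{lemma}\label{lem:nilpotent}
Let $\Lambda$ be $\bbZ$ or $\bbQ$, and suppose that $c=\cd_\Lambda Z$ is
finite. If the image of $e$ in $H^*(W;\Lambda)$ is nilpotent, then
$\cd_\Lambda W=c-1$.
\end{lemma}

\begin{proof}
For a $\Lambda W$-module $M$ the cohomological Gysin sequence reads
\[
H^{n+1}(Z;M)\to H^n(W;M)\xrightarrow{e\cup-}H^{n+2}(W;M).
\]
So all powers of $e$ act injectively on $H^n(W;M)$ for $n\ge c$. They act
through their images in $H^*(W;\Lambda)$, and hence these groups vanish. This
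gives $\cd_\Lambda W\le c-1$. The Lyndon--Hochschild--Serre spectral sequence
gives $c\le\cd_\Lambda W+1$.
\end{proof}

\begin{lemma}\label{lem:evaluation}
Let $R$ be $\bbZ$ or $\bbZ_{(p)}$. If the homomorphism
$\langle e^j,-\rangle\colon H_{2j}(W;R)\to R$ is zero, then $e^j=0$ in
$H^{2j}(W;\bbQ)$.
\end{lemma}

\begin{proof}
We have $H^{2j}(W;\bbQ)=\hom_\bbQ(H_{2j}(W;R)\otimes\bbQ,\bbQ)$.
\end{proof}

\section{Almost trivial and reduced torsion modules}\label{sec:modules}

In Sections~\ref{sec:modules} to~\ref{sec:proof} we fix a prime $p$ and put
$R=\bbZ_{(p)}$. As in \cite[Section~4]{LRV}, an $R$-module is \emph{almost
trivial} if it is annihilated by a single non-zero integer. It is
\emph{divisible} if multiplication by $p$ is surjective. A \emph{reduced
torsion module} is a torsion $R$-module without non-zero divisible submodules.

\begin{lemma}\label{lem:reduced}
\begin{enumerate}
\item A homomorphism from a divisible module to $R$, or to a reduced torsion
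module, is zero.
\item A direct sum of reduced torsion modules is a reduced torsion module.
\item If $f\colon M\to N$ has almost trivial kernel and $N$ is a reduced
torsion module, then so is $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of a divisible module is divisible, and $\bigcap_kp^kR=0$. This
gives (1). For (2), apply (1) to the projections onto the summands. In (3) the
module $M$ is clearly torsion. By (1) a divisible submodule of $M$ lies in the
kernel of $f$. It is then annihilated by a power of $p$, and so it is zero.
\end{proof}

\begin{lemma}\label{lem:Cp}
Let $V\to W$ be a surjection of groups whose kernel has order $p$. If
$H_n(W;R)$ is a reduced torsion module, then so is $H_n(V;R)$.
\end{lemma}

\begin{proof}
In the Lyndon--Hochschild--Serre spectral sequence the terms
$H_s(W;H_q(\bbZ/p;R))$ with $q>0$ are annihilated by $p$. So the kernel of
$H_n(V;R)\to H_n(W;R)$ is annihilated by $p^n$. Apply
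Lemma~\ref{lem:reduced}~(3).
\end{proof}

\section{Homology relative to the roots}\label{sec:roots}

In this section $G$, $X$ and $p$ satisfy (A) and (B), and $g$ is an arbitrary
element of infinite order. Condition (C) is not used. Homology has
coefficients in $R$.

Every $h\in\Rt(g)$ has infinite order and satisfies $h\in Z_h\subset Z_g$.
Conjugation makes $\Rt(g)$ into a $W_g$-set, and hence into a $Z_g^{(m)}$-set.
The stabilizer of $h$ in $W_g$ is $Z_h/\langle g\rangle$. Put
\[
B'=EW_g\times_{W_g}\Rt(g),\qquad L_n(g)=H_n(BW_g,B').
\]
The homology of $B'$ is
\[
P_n(g)=\bigoplus_{(h)\in Z_g\backslash\Rt(g)}H_n(Z_h/\langle g\rangle),
\]
so that we have a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to P_n(g)\to H_n(W_g)\to L_n(g)\to P_{n-1}(g)\to\cdots .
\end{equation}
The pullback to $B'$ of the circle bundle with Euler class $me$ has total
space
\[
E'_m=EZ_g^{(m)}\times_{Z_g^{(m)}}\Rt(g).
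\]

\begin{lemma}\label{lem:vanishing}
For $m=1$ and for $m=p$ we have $H_n(BZ_g^{(m)},E'_m)=0$ whenever $n>pd+1$.
\end{lemma}

\begin{proof}
Every subgroup of $G$ acts on $X$ with finite isotropy groups of order prime
to $p$. Its homology with coefficients in $R$ therefore vanishes above degree
$d$. Since $E'_1$ is a disjoint union of spaces $BZ_h$, this settles the case
$m=1$.

Let $m=p$ and write $\Gamma=Z_g^{(p)}$. By equivariant simplicial
approximation we may assume that $X$ is a simplicial complex with a simplicial
$G$-action. Let $\mathcal X$ be its poset of simplices. The group $\Gamma$
acts on the product poset $\mathcal X^p$ by
\[
z(x_1,\ldots,x_p)=(zx_1,\ldots,zx_p),\qquad
\tau(x_1,\ldots,x_p)=(x_2,\ldots,x_p,gx_1),
\]
where $z\in Z_g$. This is well defined, since $g$ is central in $Z_g$ and
$\tau^p$ acts as $g$. The order complex $Y$ of $\mathcal X^p$ is a
contractible $\Gamma$-$CW$-complex of dimension $pd$. An element that
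preserves a simplex of $Y$ fixes it pointwise.

By (B), a subgroup of order $p$ in $\Gamma$ maps isomorphically onto
$\Gamma/Z_g=\bbZ/p$. So it has a unique generator of the form
$w_h=h^{-1}\tau$ with $h\in Z_g$. Because $w_h^p=h^{-p}g$, the assignment
$h\mapsto\langle w_h\rangle$ is a $\Gamma$-equivariant bijection from $\Rt(g)$
to the set of subgroups of order $p$. The elements of $\mathcal X^p$ fixed by
$w_h$ are precisely the tuples $(x,hx,\ldots,h^{p-1}x)$. Hence the fixed point
set $Y^{w_h}$ is homeomorphic to $X$, and so it is contractible. Put
\[
Y'=\coprod_{h\in\Rt(g)}Y^{w_h}.
\]
The $\Gamma$-maps $Y'\to\Rt(g)$ and $Y\to\mathrm{pt}$ are non-equivariant
homotopy equivalences. The groups we have to compute are therefore the
relative homology groups of the map
\[
E\Gamma\times_\Gamma Y'\to E\Gamma\times_\Gamma Y
\]
induced by the inclusions of the fixed point sets.

Filter both sides by the skeleta of $Y'$ and $Y$. Consider an $s$-simplex of
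$Y$ with stabilizer $F$. The simplices of $Y'$ above it correspond to the set
$\mathcal S_F$ of subgroups of order $p$ in $F$. Its orbit thus contributes to
$E^1_{s,q}$ the $q$-th relative homology group of the map
\begin{equation}\label{eq:local}
EF\times_F\mathcal S_F\to BF .
\end{equation}
The group $F\cap Z_g$ fixes a simplex of $X$, so it is finite of order prime
to $p$. There are two cases.

If $F\subset Z_g$, then $\mathcal S_F$ is empty and $H_q(F)=0$ for $q>0$.

Otherwise $F$ maps onto $\bbZ/p$ with kernel of order prime to $p$. Then
$\mathcal S_F$ is the set of Sylow $p$-subgroups of $F$, and \eqref{eq:local}
is the map $BN\to BF$, where $N$ is the normalizer of one of them. The group
$N$ also maps onto $\bbZ/p$ with kernel of order prime to $p$. So both
$H_*(N)$ and $H_*(F)$ map isomorphically to $H_*(\bbZ/p)$, and
\eqref{eq:local} is a homology isomorphism.

It follows that $E^1_{s,q}=0$ unless $q=0$ and $s\le pd$. This proves the
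lemma.
\end{proof}

\begin{proposition}\label{pro:divisible}
For $n>pd$ the map $e\cap-\colon L_{n+2}(g)\to L_n(g)$ is bijective, and
multiplication by $p$ is bijective on $L_n(g)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:vanishing} the outer terms of \eqref{eq:gysin} vanish for
$m=1$ and for $m=p$. So both $e\cap-$ and $pe\cap-$ are isomorphisms
$L_{n+2}(g)\to L_n(g)$. The second is the first followed by multiplication
by~$p$.
\end{proof}

\section{The dimension of the groups $W_g$}\label{sec:proof}

We now prove Theorem~\ref{the:main} and Addendum~\ref{add}. We keep
assumptions (A) and (B), and homology still has coefficients in $R$. The
argument is an induction over the roots of $g$, for which we need a statement
stronger than rational vanishing. Call an element $g$ of infinite order
\emph{tame} if $H_n(W_g)$ is a reduced torsion module for all $n>pd$.

\begin{lemma}\label{lem:step}
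Let $g$ have infinite order and suppose that every $h\in\Rt(g)$ is tame. Then:
\begin{enumerate}
\item $\cd_\bbQ W_g=\cd_\bbQ Z_g-1$.
\item The map $P_n(g)\to H_n(W_g)$ is bijective for $n>pd$.
\item The element $g$ is tame.
\end{enumerate}
\end{lemma}

The hypothesis is vacuous if $g$ has no $p$-th root.

\begin{proof}
For $h\in\Rt(g)$ the kernel of $Z_h/\langle g\rangle\to W_h$ has order $p$. By
Lemma~\ref{lem:Cp} and Lemma~\ref{lem:reduced}~(2), the module $P_n(g)$ is a
reduced torsion module for $n>pd$. By Proposition~\ref{pro:divisible}, the
module $L_n(g)$ is divisible for $n>pd$. Hence for $n>pd+1$ the boundary map
$L_n(g)\to P_{n-1}(g)$ is zero, and \eqref{eq:les} yields an exact sequence
\begin{equation}\label{eq:short}
P_n(g)\to H_n(W_g)\to L_n(g)\to0 .
\end{equation}

Choose $j$ with $2j>pd+1$, and consider
$\langle e^j,-\rangle\colon H_{2j}(W_g)\to R$. It vanishes on the image of the
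torsion module $P_{2j}(g)$. By \eqref{eq:short} it factors through the
divisible module $L_{2j}(g)$, so it is zero. Lemma~\ref{lem:evaluation} shows
that $e^j=0$ in $H^{2j}(W_g;\bbQ)$. Condition (A) implies
$\cd_\bbQ Z_g\le d$, and so (1) follows from Lemma~\ref{lem:nilpotent}.

By (1), $H_n(W_g)$ is a torsion module for $n\ge d$. By \eqref{eq:short} so is
$L_n(g)$ for $n>pd+1$. But multiplication by $p$ is injective on $L_n(g)$, so
this module is zero. The periodicity in Proposition~\ref{pro:divisible}
extends the vanishing to all $n>pd$. Now \eqref{eq:les} gives (2), and (2)
implies (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main} and Addendum~\ref{add}]
By Lemma~\ref{lem:step}~(3), an element of infinite order that is not tame has
a $p$-th root that is not tame. Iterating, we obtain a $p$-tower over it. So
every element of infinite order without a $p$-tower is tame.

If $g$ satisfies (C), then so does every $h\in\Rt(g)$. Hence
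Lemma~\ref{lem:step} applies to $g$. Its assertions (1) and (2) are the
theorem and the addendum.
\end{proof}

\section{Commuting homotopy limits and assembly}

In this section we prove Corollary~\ref{cor:HP}. We use two known results.
The first is Burghelea's computation \cite{Bu}:
\begin{align*}
HH_n(\bbQ G)&\cong\bigoplus_{(g)}H_n(Z_g;\bbQ),\\
HC_n(\bbQ G)&\cong\bigoplus_{(g),\ |g|<\infty}\ \bigoplus_{j\ge0}
H_{n-2j}(Z_g;\bbQ)\ \oplus\bigoplus_{(g),\ |g|=\infty}H_n(W_g;\bbQ).
\end{align*}
Connes' exact sequence respects the decomposition by conjugacy classes. The
assembly map $BG_+\sma\bfHC(\bbQ)\to\bfHC(\bbQ G)$ induces the inclusion of
the summand for $g=1$.

The second is the theorem of L\"uck and Reich \cite{LR06} that for every group
the assembly map
\[
EG(\Cyc)_+\sma_{\Or(G)}\bfHC\to\bfHC(\bbQ G)
\]
is a weak equivalence. It identifies the target of $\bft$ with
$\bfHP(\bbQ G)$, and $\bft$ itself with the assembly map for $\bfHP$ and the
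family $\Cyc$.

Suppose that $\cd_\bbQ G\le d$. Then $HH_n(\bbQ G)=0$ for $n>d$, and so
$S\colon HC_{n+2}(\bbQ G)\to HC_n(\bbQ G)$ is bijective for $n\ge d$. The
Milnor sequence gives
\begin{equation}\label{eq:stable}
HP_n(\bbQ G)\xrightarrow{\ \cong\ }HC_{n+2i}(\bbQ G)
\qquad\text{for $i\ge0$ with $n+2i\ge d$.}
\end{equation}

\begin{lemma}\label{lem:reformulation}
Let $G$ have a $d$-dimensional model for $BG$. The following are equivalent:
\begin{enumerate}
\item For each $g\ne1$ we have $H_n(W_g;\bbQ)=0$ for all large $n$.
\item The assembly map $BG_+\sma\bfHP(\bbQ)\to\bfHP(\bbQ G)$ is a weak
equivalence.
\item The map $\bft$ is a weak equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
The homotopy fiber of $\bfHP(\bbQ)\to\Sigma^{-2i}\bfHC(\bbQ)$ has homotopy
groups only in degrees below $-2i$. Since $BG$ is finite dimensional, the
induced map
\[
\pi_n\bigl(BG_+\sma\bfHP(\bbQ)\bigr)\to\pi_{n+2i}\bigl(BG_+\sma\bfHC(\bbQ)\bigr)
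\]
is bijective for large $i$. Together with \eqref{eq:stable}, this identifies
$\pi_n$ of the map in (2) with the inclusion of the summand for $g=1$ into
$HC_{n+2i}(\bbQ G)$. The complementary summand is
$\bigoplus_{(g)\ne(1)}H_{n+2i}(W_g;\bbQ)$. Each of these groups is
$2$-periodic from degree $d$ on. So (1) and (2) are equivalent.

The infinite cyclic group satisfies (1), since all its groups $W_g$ with
$g\ne1$ are finite. Hence (2) holds for every cyclic subgroup of $G$. By the
transitivity principle for assembly maps \cite{LR05}, the map
$EG\to EG(\Cyc)$ becomes a weak equivalence after applying
$(-)_+\sma_{\Or(G)}\bfHP$. So (2) and (3) are equivalent.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:HP}]
Let $d$ be the dimension of $BG_0$. Then $\cd_\bbQ G\le d$. Consider $g\in G$
of infinite order and choose $k\ge1$ with $g^k\in G_0$. As $g^k$ is not
exceptional in $G_0$, Theorem~\ref{the:main} applies to $G_0$, $g^k$,
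$X=EG_0$ and a suitable prime. Its conclusion passes to subgroups, so
\[
U=(Z_g\cap G_0)/\langle g^k\rangle
\]
satisfies $\cd_\bbQ U\le d-1$. The map $U\to W_g$ has finite kernel and its
image has finite index. It is therefore surjective on rational homology, and
$H_n(W_g;\bbQ)=0$ for $n\ge d$.

The formula for $HP_n(\bbQ G)$ now follows from \eqref{eq:stable} and
Burghelea's computation. The last assertion follows from
Lemma~\ref{lem:reformulation}.
\end{proof}

\section{The integral version}

We use Serre's theorem \cite{Se}, \cite[Theorem~VIII.3.1]{Br}: a torsion-free
group has the same cohomological dimension as each of its subgroups of finite
index.

\begin{proof}[Proof of Theorem~\ref{the:integral}]
The centralizer $Z$ of $C$ has index at most two in $G$. By Serre's theorem,
applied to $G$ and to $G/C$, it suffices to treat $Z$. Let $g$ generate $C$,
and put $W=Z/C$ and $c=\cd Z$.

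For every $m\ge1$ the group $Z^{(m)}$ is an extension of $W$ by an infinite
cyclic group, so it is torsion-free. By Serre's theorem $\cd Z^{(m)}=c$. The
Gysin sequence \eqref{eq:gysin} with $B'=\emptyset$ shows that
\[
me\cap-\colon H_{n+2}(W;\bbZ)\to H_n(W;\bbZ)
\]
is bijective for all $n\ge c$ and all $m\ge1$. Hence $H_n(W;\bbZ)$ is a
$\bbQ$-vector space for $n\ge c$.

A $\bbQ$-vector space has no non-zero homomorphism to $\bbZ$. By
Lemma~\ref{lem:evaluation} the class $e$ is thus nilpotent in $H^*(W;\bbQ)$,
and Lemma~\ref{lem:nilpotent} gives $\cd_\bbQ W\le c-1$. Consequently
\[
H_n(W;\bbZ)\cong H_n(W;\bbQ)=0\qquad\text{for }n\ge c .
\]
The universal coefficient theorem gives $H^n(W;\bbZ)=0$ for $n>c$. So $e$ is
nilpotent in $H^*(W;\bbZ)$ as well. A second application of
Lemma~\ref{lem:nilpotent} gives $\cd W=c-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Talelli}]
Let $Z$ be the central extension of $W$ by an infinite cyclic group $C$ that
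is classified by $x$. For a $\bbZ Z$-module $M$ the Lyndon--Hochschild--Serre
spectral sequence has two rows. It gives a long exact sequence
\[
\cdots\to H^n(W;M^C)\to H^n(Z;M)\to H^{n-1}(W;M_C)\to H^{n+1}(W;M^C)\to\cdots,
\]
which is compatible with the cup product with $x$. By the Five-Lemma, the cup
product with the image of $x$ in $H^2(Z;\bbZ)$ is bijective on $H^n(Z;M)$ for
$n\ge k+2$. This image is zero. Hence $\cd Z\le k+1$, and
Theorem~\ref{the:integral} applies.
\end{proof}

\begin{example}
Let $G$ be the fundamental group of a closed aspherical $n$-manifold, and let
$g\ne1$ be a central element that is not exceptional. Then
$W=G/\langle g\rangle$ is a Poincar\'e duality group of dimension $n-1$ over
$\bbQ$.

Indeed, $W$ is of type $FP_\infty$, being the quotient of such a group by an
infinite cyclic normal subgroup. By Theorem~\ref{the:main} it is of type $FP$
over $\bbQ$. Moreover $H^{i-1}(W;\bbQ W)\cong H^i(G;\bbQ G)$, which is $\bbQ$
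for $i=n$ and zero otherwise. If $W$ is torsion-free, then
Theorem~\ref{the:integral} gives the same conclusion over $\bbZ$.
\end{example}

\section{Classifying spaces for the family of virtually cyclic subgroups}
\label{sec:families}

It remains to prove Corollary~\ref{cor:VCyc}. We use the pushout construction
of L\"uck and Weiermann \cite{LW}. The new input is the bound on the dimension
of the quotients $N_GC/C$.

\begin{proof}[Proof of Corollary~\ref{cor:VCyc}]
We may assume $G\ne1$. Since $G$ is torsion-free, its virtually cyclic
subgroups are cyclic.

Let $C$ be a maximal cyclic subgroup and $N=N_GC$ its normalizer. Suppose that
$x\in N$ is non-trivial and $x^k\in C$ for some $k\ge1$. The maximal cyclic
subgroup containing $x$ contains the non-trivial element $x^k$, so it is $C$.
Hence $N/C$ is torsion-free, and Theorem~\ref{the:integral} gives
$\cd N/C\le d-1$. If $d=1$, then $N/C$ is trivial. If $d\ge2$, then by the
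Eilenberg--Ganea theorem \cite[Section~VIII.7]{Br} there is a model for
$E(N/C)$ of dimension at most $\max\{d-1,3\}$. In both cases we have a model
of dimension at most $d+1$.

Let $C$ run through representatives of the conjugacy classes of maximal cyclic
subgroups, and choose cellular $N_GC$-maps $EG\to E(N_GC/C)$. Let $T$ be the
double mapping cylinder of
\[
EG\longleftarrow\coprod_C G\times_{N_GC}EG\longrightarrow
\coprod_C G\times_{N_GC}E(N_GC/C).
\]
It is a $G$-$CW$-complex of dimension at most $d+1$. The right hand map is a
non-equivariant homotopy equivalence, so $T$ is contractible. For a subgroup
$H\ne1$, the fixed point set $T^H$ consists of one contractible component for
each maximal cyclic subgroup that contains $H$. There is exactly one such
subgroup if $H$ is cyclic, and there is none otherwise. Hence $T$ is a model
for $EG(\VCyc)$.
\end{proof}

\end{document}
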